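\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
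\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\Gbar}{\overline{\Gamma}}

\title{Hermitian bundles and the average rank of bielliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Given an elliptic curve $E$ over $\Q$ and a line bundle $M$ on $E$ of degree $g-1\geq 2$, we order the genus $g$ curves $z^2=f$ by the height of the integral section $f$ of $M^2$. We show that their Jacobians have bounded average rank. The proof passes from Selmer elements to Hermitian vector bundles on $E$, and counts these bundles by means of Hecke transformations.
\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

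\section*{Introduction}

\paragraph*{Motivation.} Consider a family of curves over $\Q$, ordered by the size of the coefficients of their equations. A basic problem is to show that the Mordell--Weil ranks of their Jacobians are bounded on average. Bhargava and Shankar solved it for elliptic curves \cite{BS}. Bhargava--Gross and Shankar--Wang solved it for hyperelliptic curves of any genus with a marked point \cite{BG,SW}. In each case, one bounds the 2-Selmer group by counting integral orbits in a coregular representation.

Laga has carried out this programme for the families attached to the simply laced Dynkin diagrams \cite{LagaADE}, and for a family of bielliptic curves of genus 3 attached to $F_4$ \cite{LagaPrym}. The supply of suitable representations is limited, however, and the non-hyperelliptic curves of genus greater than 1 in these works all have genus 3 or 4. For non-hyperelliptic curves of large genus, the unconditional results that we know concern twists of a fixed abelian variety; see e.g.\ \cite{BKLS,ShW}.

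In this paper we solve the problem for double covers of a fixed elliptic curve, in every genus $g\geq 3$. These curves depend on $2g-3$ moduli and have no marked point. By the Castelnuovo--Severi inequality, none of them is hyperelliptic when $g\geq 4$.

\paragraph*{Description of main results.} Let $E$ be an elliptic curve over $\Q$, let $M$ be a line bundle on $E$ of degree $m\geq 2$, and put $n=2m$. Fix an identification $H^0(E,M^2)=\Q^n$. Let $\cF(X)$ be the set of non-zero $f\in\Z^n$ with $\|f\|\leq X$ whose divisor $D_f$ is reduced. Then $\#\cF(X)\asymp X^n$. Each such $f$ defines a double cover
\[ C_f : z^2=f \]
of $E$, of genus $m+1$, whose Jacobian we denote by $J_f$. For example, if $E$ is given by $y^2=x^3+ax+b$ and $M=\cO(mO)$, then $C_f$ is obtained by adjoining the equation
\[ z^2=u(x)+yv(x),\qquad u,v\in\Z[x],\quad \deg u\leq m,\quad \deg v\leq m-2. \]
Every double cover of an elliptic curve over $\Q$ of genus at least 3 arises from some choice of $E$, $M$ and $f$.

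\begin{introtheorem}\label{thm_rank} For every $E$ and $M$ as above,
\[ \limsup_{X\to\infty}\ \frac{1}{\#\cF(X)}\sum_{f\in\cF(X)}\rank J_f(\Q)<\infty. \]
\end{introtheorem}

We deduce this from a statement about Selmer groups, which also holds for class groups. Write $D_f=\Spec K_f$, so that $K_f$ is an \'etale $\Q$-algebra of degree $n$. Let $\cF^\circ(X)\subset\cF(X)$ be the subset on which $K_f$ is a field with no subfields other than $\Q$ and itself. This subset has density 1.

\begin{introtheorem}\label{thm_moments} Let $s(f)$ denote either $\#\Sel_2 J_f$ or $\#\Cl(K_f)[2]$.
\begin{enumerate}
\item For every $0<\sigma<1$, we have $\sum_{f\in\cF^\circ(X)}s(f)^\sigma\ll_\sigma X^n$.
\item For some $\sigma>0$, we have $\sum_{f\in\cF(X)}s(f)^\sigma\ll X^n$.
\end{enumerate}
\end{introtheorem}

In particular, all moments of the rank are bounded, and the curves with $\rank J_f(\Q)\geq r$ have upper density $O_\sigma(2^{-\sigma r})$ for every $\sigma<1$. The statement about class groups is a counterpart, for fields cut out on $E$, of results for the fields cut out on $\PP^1$ by binary forms \cite{HSV,Swa}.

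\paragraph*{Methods.} A standard descent reduces both theorems to counting certain classes in $K_f^\times/K_f^{\times 2}$. Such a class defines a self-dual torsion sheaf supported on $D_f$. On $\PP^1$, a sheaf of this kind is the cokernel of a pencil of symmetric matrices, and one counts the matrices. On $E$ we use no linear parametrization. Instead, the Fourier--Mukai transform turns the sheaf into a vector bundle $V$ of rank $n$, with a form which is Hermitian for the involution $\iota=[-1]$ of $E$.

The fibres of $V$ at the 2-torsion points are split quadratic spaces. Modifying $V$ along Lagrangian subspaces of these fibres gives a skew-Hermitian bundle. The change of sign is useful because skew-Hermitian bundles have large automorphism groups. After at most one further Hecke transformation, a general one becomes $W\oplus\iota^*W^\vee$, with $W$ stable of degree 1. This bundle is rigid once its determinant is fixed, and its integral models can be counted by a volume computation. This gives the main term $X^n$.

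We take the Lagrangians to be spanned by short vectors, which keeps the number of ways of reversing the modification small. The price is that the resulting bundle need not be general. We therefore prove a second bound, valid for all skew-Hermitian bundles, in which a bundle is weighted by the reciprocal of its number of small integral Higgs fields. Together, the two bounds account for all classes except those which carry very many nilpotent Higgs fields. A residue argument shows that, up to scalars, there are only boundedly many of these for each $f\in\cF^\circ(X)$.

\paragraph*{Other remarks.} Our bounds depend on $E$ and $M$, and in particular on the genus. We do not compute any average exactly, and we do not prove the first part of Theorem \ref{thm_moments} with $\sigma=1$.

Several ingredients come from elsewhere. Hermitian and skew-Hermitian bundles are the anti-invariant bundles studied by Zelaci \cite{Zel}, and the use of Hecke correspondences to compare moduli of bundles goes back to Narasimhan and Ramanan \cite{NR}. The compactification in \S\ref{sec_all} is a version of Drinfeld's \cite{BrG}. Measuring a rational point by the slopes of its tangent lattice is an idea of Peyre \cite{Pey}. Lemma \ref{lem_special} is a variant of the isotropy of the global nilpotent cone, proved by Laumon \cite{Lau}.

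\paragraph*{Organization of this paper.} Section \ref{sec_background} collects what we need about lattices, descent, and bundles on $E$. Section \ref{sec_stacks} sets up a way of counting integral points on quotient stacks, and \S\ref{sec_hermitian} proves the two bounds for skew-Hermitian bundles. The theorems are deduced in \S\ref{sec_curves}.

\paragraph*{Notation.} We keep $E$, $M$, $m$ and $n$ fixed, and implied constants may depend on them. We write $O$ for the origin of $E$, and $\pi$ for a local parameter at $O$ with $\iota^*\pi=-\pi$. The fibre of a bundle $V$ at a point $P$ is $V_P$. The adele ring of $\Q$ is $\A$, and gothic letters denote Lie algebras. From now on the genus is written $m+1$, and $g$ denotes an element of a group. We always take $X\geq 2$.

\section{Background}\label{sec_background}

\subsection{Lattices}

Let $k$ be a fixed number field. A \emph{lattice} over $k$ is a finitely generated projective $\cO_k$-module $B$, with a Hermitian norm at each infinite place. All our lattices have bounded rank. The degree of $B$ is minus the logarithm of its covolume. Duals, tensor products, subspaces of $B\otimes k$, and quotients by subspaces inherit lattice structures, and the degree is additive in exact sequences up to $O(1)$.

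A family of linear maps between lattices is \emph{bounded} if their norms and denominators are bounded. A bounded bijection decreases the degree by at most $O(1)$. An \emph{equivalence} is a bijection which is bounded in both directions. By reduction theory, $B$ is equivalent to an orthogonal sum of lines. Their degrees $\mu_i$, the \emph{slopes} of $B$, are well-defined up to $O(1)$. Let $h(B)\geq 0$ be the largest degree of a subspace. Then
\[ h(B)=\sum_i\max(\mu_i,0)+O(1)=\log\#\{v\in B:\|v\|\leq 1\}+O(1). \]
Up to $O(1)$, the function $h$ is subadditive in exact sequences, and the slopes of an extension lie between the extreme slopes of its two constituents. Let $B(t)$ be obtained by rescaling the norms so as to add $t$ to every slope. A line of degree at least $-t$ contains a non-zero vector of bounded norm in $B(t)$, so
\begin{equation}\label{eq_lines} \#\{\text{lines in $B$ of degree}\geq -t\}\ll e^{h(B(t))}. \end{equation}

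\begin{lemma}\label{lem_lattices}
\begin{enumerate}
\item The number of lines $\ell\subset B$ for which $\Hom(\ell,B/\ell)$ has slopes $\geq -O(1)$ and degree $\leq t$ is $O(e^t)$.
\item Suppose that $B$ has rank $2m$ and that an alternating form gives an equivalence $B\cong B^\vee$. Let $\tau\geq0$ and $-\tau\leq a_1\leq\dots\leq a_m$. The number of Lagrangians in $B$ with slopes $-a_i+O(1)$ is $\ll\exp\big((m+1)\sum_i a_i+O(\tau)\big)$.
\item Suppose that $B$ has rank $2m$ and that a split symmetric form gives an equivalence $B\cong B^\vee$. Then $B$ is equivalent to the orthogonal sum of the lines spanned by a hyperbolic basis $v_1,\dots,v_m,v_1^*,\dots,v_m^*$. The lines $kv_i$ and $kv_i^*$ have degrees $d_i+O(1)$ and $-d_i+O(1)$, where $d_1\geq\dots\geq d_m\geq 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item Let $-a$ be the least degree of such a line $\ell$. The slopes of $B(a)$ are $\geq -O(1)$, so $h(B(a))=\deg\Hom(\ell,B/\ell)+O(1)$. Now use (\ref{eq_lines}).
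\item If one such Lagrangian $\Lambda$ exists, then $B$ is an extension of $\Lambda^\vee$ by $\Lambda$, and so
\[ h(B(a_1))\leq ma_1+\textstyle\sum_i a_i+O(1+\tau). \]
Each $\Lambda$ contains a line $\ell$ of degree $-a_1+O(1)$ for which the Lagrangian $\Lambda/\ell\subset\ell^\perp/\ell$ has slopes $-a_i+O(1)$, $i\geq2$. By induction on $m$, there are $\ll\exp(m\sum_{i\geq 2}a_i+O(\tau))$ choices of $\Lambda$ for each $\ell$. Multiplying by the bound (\ref{eq_lines}) gives the result.
\item Up to equivalence, $B$ is the translate of the standard lattice by an adelic point of the split orthogonal group. By reduction theory \cite[Ch.\ 4--5]{PR}, we can move this point into a Siegel set. Exchanging $v_m$ and $v_m^*$ if necessary makes $d_m\geq 0$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Descent}\label{sec_descent}

Fix a finite set $S$ of primes, containing 2, such that $E$, $M$ and the chosen basis of $H^0(E,M^2)$ extend over $\Z[1/S]$. We will enlarge $S$ once more in \S\ref{sec_construction}. If $f$ is primitive, then its divisor on this model of $E$ is the spectrum of a $\Z[1/S]$-order $R_f\subset K_f$. The discriminant of $R_f$ is generated by $\Delta(f)$, where the squarefree homogeneous polynomial $\Delta$ is an equation of the dual variety of $E\subset\PP^{n-1}$. Put
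\[ S_f=S\cup\{p : p^2\mid\Delta(f)\}. \]
If $p\notin S_f$, then $f$ is primitive at $p$ and $R_f\otimes\Z_p$ is maximal. The inertia group $I_p$ acts on $D_f(\Qbar)$ either trivially or through a transposition.

\begin{definition} We write $\Gamma_f\subset K_f^\times/K_f^{\times2}$ for the group of classes which are squares in $K_f\otimes\Q_v$ for all $v\in S_f\cup\{\infty\}$, and have even valuation at all other primes. We write $\Gbar_f$ for its image in $K_f^\times/\Q^\times K_f^{\times 2}$.
\end{definition}

\begin{lemma}\label{lem_descent} Let $f\in\cF(X)$, and let $s(f)$ be as in Theorem \ref{thm_moments}. Then $s(f)\leq 2^{O(\#S_f)}\,\#\Gbar_f$ and $s(f)\leq X^{O(1)}$.
\end{lemma}
\begin{proof}
Let $U_f\subset K_f^\times/K_f^{\times2}$ be the group of classes with even valuation outside $S_f$. Its order agrees with those of $\Cl(K_f)[2]$ and $\Gamma_f$, up to factors $2^{O(\#S_f)}$. Every $p\notin S_f$ has an unramified prime above it, so the kernel of $\Gamma_f\to\Gbar_f$ is represented by $S_f$-units of $\Q$. Both $\#\Cl(K_f)$ and $2^{\#S_f}$ are $X^{O(1)}$. It therefore suffices to show that $\#\Sel_2J_f\leq 2^{O(\#S_f)}\#U_f$.

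For a finite Galois module $A$, let $\cU(A)\subset H^1(\Q,A)$ consist of the classes which vanish on $I_p$ for all $p\notin S_f$. At such a prime, either $C_f$ has good reduction, or the model $z^2=f$ is regular and its special fibre is geometrically irreducible with one node. The N\'eron model of $J_f$ thus has connected special fibre, of toric rank at most 1. It follows that $\Sel_2J_f\subset\cU(J_f[2])$, and that $\dim J_f[2]^{I_p}\geq n+1$.

Let $\widetilde A$ be the module of subsets of $D_f(\Qbar)$ of even cardinality, and let $A$ be its quotient by the full subset. The module $J_f[2]$ has a filtration with graded pieces $E[2]$, $A$, $E[2]$; see \cite{Mum}. If $I_p$ acts through a transposition, then the invariants of these pieces have dimensions $2$, $n-3$, $2$, because $n\geq4$. These add up to $n+1$, so the filtration remains exact on $I_p$-invariants for every $p\notin S_f$. Hence
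\[ \#\Sel_2J_f\leq\#\cU(E[2])^2\,\#\cU(A)\leq 2^{O(\#S_f)}\#\cU(A). \]

The map $\widetilde A^{I_p}\to A^{I_p}$ is also surjective for $p\notin S_f$. The obstruction in $\operatorname{Br}(\Q)[2]$ to lifting an element of $\cU(A)$ to $H^1(\Q,\widetilde A)$ therefore vanishes outside $S_f\cup\{\infty\}$. So a subgroup of index $2^{O(\#S_f)}$ lifts, and each lift can be moved into $\cU(\widetilde A)$ by an element of $H^1(\Q,\mu_2)$. Finally, the natural map $\cU(\widetilde A)\to U_f$ has kernel of order at most 2.
\end{proof}

We will use the theorem of Cohen and Serre that a thin subset of $\Q^r$ contains $O(X^{r-1/3})$ integral points of norm at most $X$; a stronger bound is proved in \cite[\S 13]{Ser}.

\begin{lemma}\label{lem_sieve} We have $\#(\cF(X)-\cF^\circ(X))\ll X^{n-1/3}$. For every $C\geq1$, we have $\sum_{f\in\cF(X)}C^{\#S_f}\ll_C X^n$.
\end{lemma}
\begin{proof}
Since $M^2$ is very ample, the variety of triples $(P,P',f)$ with $P\neq P'$ and $f(P)=f(P')=0$ is irreducible. The monodromy of the universal divisor is thus doubly transitive. Outside a thin set the same holds for the Galois group of $K_f$, which proves the first assertion.

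The set $S_f$ has $O(1)$ elements greater than $X^{1/4}$. The others can be divided into $O(1)$ groups, each with product at most $X^{1/2}$. Hence $C^{\#S_f}\ll\sum_d C_1^{\omega(d)}$ for some $C_1$, where $d$ runs over the squarefree integers prime to $S$ with $d^2\leq X$ and $d^2\mid\Delta(f)$. Since $\Delta$ is squarefree, the condition $p^2\mid\Delta(f)$ has density $O(p^{-2})$. The sum in the lemma is therefore $\ll X^n\prod_p(1+O(p^{-2}))$.
\end{proof}

\subsection{Vector bundles on $E$}\label{sec_bundles}

We use the following facts in characteristic 0; see \cite{Ati,Muk}. A tensor product of semistable bundles is semistable. A semistable bundle of coprime rank and degree is stable, has automorphism group $\Gm$, and is determined by its rank and determinant. We call a bundle \emph{positive} if all its Harder--Narasimhan factors have positive degree. A positive bundle has vanishing $H^1$, so every Harder--Narasimhan filtration splits.

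Let $\Phi$ be the Fourier--Mukai transform, an autoequivalence of the derived category of $E$. It identifies the stack of sheaves of length $r$ with the stack of semistable bundles of rank $r$ and degree 0. For such a sheaf $F$ we have
\[ \Phi(F)_O=H^0(F),\qquad \Phi(\mathcal{E}xt^1(F,\omega_E))\cong\iota^*\Phi(F)^\vee. \]
The transform of $\cO_E[1]$ is the skyscraper sheaf $\cO_O$. Every stable bundle of rank $m$ and degree 1 is the transform of $M_1^{-1}[1]$, for a line bundle $M_1$ of degree $m$.

\section{Arithmetic points of a stack}\label{sec_stacks}

\subsection{Masses and tangent lattices}

Let $\cX$ be an algebraic stack over $\Q$. A \emph{chart} of $\cX$ consists of an open substack $[Y/G]$ and a compact set $\Omega=\prod_v\Omega_v\subset Y(\A)$. Here $G$ is a product of general linear groups acting linearly on a projective space $\PP^N$, and $Y\subset\PP^N$ is an invariant locally closed subscheme. Our stacks classify vector bundles on $E$ with additional linear data. Any open substack of finite type then has such a presentation, obtained by choosing a basis (a \emph{frame}) of the sections of a large twist of each bundle. Implied constants may depend on the chart.

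\begin{definition} An arithmetic point is a $G(\Q)$-orbit of pairs $x=(y,g)\in Y(\Q)\times G(\A)$ such that $g^{-1}y\in\Omega$. It has size at most $X$ if it has a representative for which the height of $y$ and the product $\prod_v\max(1,\|g_v\|,\|g_v^{-1}\|)$ are at most $X$.
\end{definition}

Informally, an arithmetic point is an object of $\cX(\Q)$ together with an integral model and a metric. Counting measure on $Y(\Q)$ and Haar measure on $G(\A)$ induce a measure on the set of arithmetic points, which we call \emph{mass}.

An equivariant vector bundle on $Y$ gives a lattice at each arithmetic point, well-defined up to equivalence: fix adelic norms on the bundle, and transport them from $g^{-1}y$ to $y$ by means of $g$. Equivariant algebraic maps, linear or multilinear, give bounded maps of lattices, because $\Omega$ is compact. The lattice attached to $\frg$ has degree 0. The Zariski tangent space $T=T_yY$ is a lattice, as a subspace of $T_y\PP^N$. We define
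\[ \chi(x)=\deg T,\qquad \psi(x)=\max\{\deg T_1 : \frg y\subset T_1\subset T\}. \]
If $\cX$ is smooth, then $\chi$ is the logarithmic anticanonical height. Let $H(x)\subset T^\vee$ be the annihilator of $\frg y$; this is the cotangent space of $\cX$ at $x$. Passing to annihilators gives
\begin{equation}\label{eq_psi} \psi(x)=\chi(x)+h(H(x)). \end{equation}

We use the following three remarks without further comment.

First, the choice of presentation does not matter. Two presentations are dominated by their fibre product, so it is enough to consider a torsor $Y'\to Y$ under a product $G_1$ of general linear groups. By Hilbert's Theorem 90, the arithmetic points above a given one have mass $\ll1$, and have mass $\gg1$ if the compact set in $Y'(\A)$ is large enough. The functions $\chi$ and $\psi$ change by $O(1)$, since the relative tangent lattice is equivalent to $\frg_1$.

Second, let $\cX'\to\cX$ be proper and representable. Preimages of compact sets are then compact. So in a suitable chart of $\cX'$, every rational lift of the object underlying an arithmetic point $x$ defines an arithmetic point above $x$. The mass of a set of such points is the integral over $x$ of the number of lifts which belong to the set.

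Third, each of our constructions is either given by rational functions on finitely many locally closed subsets, or consists of choosing lattice vectors of norm $X^{O(1)}$. By functoriality of local heights, it takes points of size at most $X$ to points of size $X^{O(1)}$. The lattices attached to such points have slopes $O(\log X)$.

\begin{lemma}\label{lem_psi} Let $\varphi:\cX'\to\cX$ be given by a map $Y'\to Y$ which is equivariant for the projection $G\times G_1\to G$. Let $x'=(y',g')$ be an arithmetic point above $x$, and let $K$ be the kernel of the differential at $y'$.
\begin{enumerate}
\item If $\varphi$ is representable, with relative tangent space $T_\varphi=K/\frg_1y'$, then $\psi(x')\leq\psi(x)+h(T_\varphi)+O(1)$.
\item Suppose that $Y$ is smooth and that, locally on $Y'$, every section of the pullback of $T_Y$ lifts to a vector field on $Y'$. Then
\[ \chi(x')=\chi(x)+\deg K+O(1),\qquad \psi(x')\geq\psi(x)+\deg K-O(1). \]
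This applies when $Y$ is smooth and $\varphi$ is smooth and representable, and then $\deg K=\deg T_\varphi+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item The group $G_1$ acts freely, so $\frg_1y'$ has degree $O(1)$. Let $T_1'$ be a subspace computing $\psi(x')$. Its intersection with $K$ contains $\frg_1y'$, and so has degree at most $h(T_\varphi)+O(1)$. The quotient maps by a bounded bijection to a subspace of $T$ containing $\frg y$.
\item Finitely many local vector fields suffice, so the differential has a bounded section, and $T_{y'}Y'/K$ is equivalent to $T$. Now take the preimage of $T$, and the preimage of a subspace computing $\psi(x)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Integration over an orbit}

Let a product $G_1$ of general linear groups act linearly on $\PP^N$. Let $y$ be a rational point whose stabilizer $A$ is connected, solvable and split, and let $Z$ be its orbit, of dimension $d$. The standard norms on the tangent bundle of $\PP^N$ induce a measure $\nu_v$ on each $Z(\Q_v)$. The total measure at $\infty$ is $O(1)$, and each residue disc of $\PP^N(\Q_p)$ has measure $O(p^{-d})$, with constants depending only on $N$ and $\deg\overline Z$. Indeed, at each point some projection onto $d$ affine coordinates has Jacobian $\gg1$, and the number of isolated points in a fibre of a projection is at most $\deg\overline Z$.

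Choose a rational basis of $\frg_1y$. The Jacobian at $g_v$ of the map $g\mapsto g^{-1}y$, transverse to its fibres, is the norm at $v$ of the wedge product of this basis. The product of these norms is $e^{-\deg(\frg_1y)}$. Integration along the fibres (cf.\ \cite[Ch.\ II]{Weil}) therefore gives, for $F\geq0$,
\begin{equation}\label{eq_orbit}
\int_{A(\Q)\backslash G_1(\A)}F(g)\,e^{-\deg(\frg_1y)}\,dg=\int_{Z(\A)}\int_{A(\Q)\backslash A(\A)}F(ag)\,da\,d\nu(g^{-1}y).
\end{equation}
Here $da$ is the right-invariant Tamagawa measure, and $\nu=\prod_v c_v\nu_v$. The convergence factors $c_p=1+O(1/p)$ give the set $G_1(\Z_p)y$ measure 1 at every prime of good reduction. If $A$ is unipotent, then $A(\Q)\backslash A(\A)$ has volume 1.

\begin{lemma}\label{lem_orbit} Let $Y'\to Y$ be equivariant for $G\times G_1\to G$. Let $Y^\circ\subset Y'$ be an invariant open subscheme whose non-empty geometric fibres over $Y$ are $G_1$-orbits. Suppose that the stabilizers in $G_1$ are all unipotent, or are all equal to a central $\Gm$. Then for every arithmetic point $x$ of $[Y/G]$ of size at most $X$,
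\[ \int e^{-\deg(\frg_1y')}\ll_\epsilon X^\epsilon, \]
where the integral is over the arithmetic points above $x$ of size at most $X$ with $y'\in Y^\circ(\Q)$.
\end{lemma}
\begin{proof}
Fix a representative $(y,g)$ of $x$ of size at most $X$. We can assume that there is a point $y'\in Y^\circ(\Q)$ above $y$ of height $X^{O(1)}$. Let $A$ be its stabilizer and $Z$ its orbit. Torsors under our stabilizers are trivial over every field. So $Z(\Q)=G_1(\Q)y'$, and by noetherian induction the transporter scheme over $Y^\circ\times_YY^\circ$ has a section on each piece of a finite stratification. Any point of $Z(\Q)$ of height $X^{O(1)}$ is thus moved to $y'$ by an element of height $X^{O(1)}$. We conclude that the domain of integration lies in the image in $A(\Q)\backslash G_1(\A)$ of the elements of size at most $X_1=X^{O(1)}$. These elements lie in $G_1(\Z_p)$ for all $p>X_1$.

We apply (\ref{eq_orbit}), translating $Z(\Q_v)$ by $g_v^{-1}$. The inner integral is $O(\log X)$. To bound the outer one, stratify $Y^\circ$ and spread out the family of stabilizers, orbits and orbit closures on each stratum. Call $p$ good if $g_p\in G(\Z_p)$ and $y'$ is a $\Z_p$-point of the model of its stratum. The product of the other primes is $X^{O(1)}$, and we can assume that it is at most $X_1$.

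Each of these other primes contributes $O(1)$, as does $\infty$, so together they contribute $O(X^\epsilon)$. A good prime $p>X_1$ contributes 1. At a good prime $p\leq X_1$, the points outside $G_1(\Z_p)y'$ reduce into the boundary of the orbit, and so lie in $O(p^{d-1})$ residue discs. Such a prime contributes $1+O(1/p)$, and the product of these factors is $\ll(\log X)^{O(1)}$.
\end{proof}

\section{Hermitian bundles}\label{sec_hermitian}

Let $\cB_r$ be the stack of vector bundles of rank $r$ on $E$. Let $\cH_r^\pm$ be the stack of rank $r$ bundles $V$ with a perfect pairing $b:V\otimes\iota^*V\to\cO_E$ such that $\iota^*b^t=\pm b$. We call these bundles Hermitian or skew-Hermitian, according to the sign. For $P\in E[2]$, the fibre $V_P$ carries a non-degenerate form, which is symmetric or alternating respectively.

These stacks are smooth. The first order deformations of $(V,b)$ form the skew-adjoint part of $H^1(\End V)$. Since $\iota$ acts by $-1$ on the invariant differential, Serre duality identifies the cotangent space of $\cH_r^\pm$ with the space of self-adjoint endomorphisms of $V$, which we call \emph{Higgs fields}. Line bundles of degree 0 are Hermitian. Tensoring with them shows that $\det:\cH_r^\pm\to\Pic^0(E)$ is smooth, and that its geometric fibres are all isomorphic.

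\subsection{Hecke transformations}\label{sec_hecke}

We use three correspondences. In each of them, both projections are smooth and projective.

\paragraph*{(I) From $\cB_r$ to $\cB_r$.} Given a line $\ell\subset V_O$, put $V'=V+\pi^{-1}\ell$. Then $V$ is recovered from a line $\ell'\subset (V'_O)^\vee$. The relative tangent spaces $T=\Hom(\ell,V_O/\ell)$ and $T'=\Hom(\ell',(V'_O)^\vee/\ell')$ of the two projections are dual to each other.

\paragraph*{(II) From $\cH_r^-$ to $\cH_r^-$.} Given a line $\ell\subset V_O$, put $V^\flat=\ker(V\to V_O/\ell^\perp)$. The dual of $V^\flat$ under $b$ is $V+\pi^{-1}\ell$. The form $\pi b$ induces a non-degenerate symmetric form on the plane $(V+\pi^{-1}\ell)/V^\flat$, in which $V/V^\flat$ is an isotropic line. The other isotropic line defines a skew-Hermitian bundle $V'$, which we call the \emph{transform of $V$ along $\ell$}. It has the same determinant as $V$, and $V$ is the transform of $V'$ along a line $\ell'$. We have
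\[ \ell'\cong\ell^\vee,\qquad \ell'^\perp/\ell'\cong\ell^\perp/\ell. \]
The relative tangent space $T=\Hom(\ell,V_O/\ell)$ is an extension of $\ell^{-2}$ by $\ell^{-1}\otimes\ell^\perp/\ell$. The space $T'=\Hom(\ell',V'_O/\ell')$ is an extension of $\ell^2$ by $\ell\otimes\ell^\perp/\ell$.

\paragraph*{(III) From $\cH_n^+$ to $\cH_n^-$.} Given a Lagrangian $\Lambda_P\subset V_P$ for each closed point $P$ of $E[2]$, put
\[ V'=\ker\Big(V\to\bigoplus_P V_P/\Lambda_P\Big)\otimes\cO(2O). \]
On $V'$, the pairing $b$ is perfect with values in $\cO(4O-E[2])$. Dividing it by an odd function with divisor $E[2]-4O$ makes $V'$ skew-Hermitian, and $\det V'\cong\det V$. The fibre $V'_P$ is an extension of $\Lambda_P$ by a Lagrangian $\Lambda'_P\cong\Lambda_P^\vee$, and the same construction applied to $(V',\Lambda'_P)$ gives back $V$. The relative tangent spaces over $\cH_n^+$ and $\cH_n^-$ are $\bigoplus_P\wedge^2\Lambda_P^\vee$ and $\bigoplus_P\Sym^2\Lambda_P$.

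\bigskip

At an arithmetic point, suppose that $\ell$ in (I) or (II) is a \emph{shortest line}, i.e.\ a line of maximal degree in $V_O$. The slopes of $V_O/\ell$ are then at most $\deg\ell+O(1)$. The descriptions above show that
\begin{equation}\label{eq_short} h(T)=O(1),\qquad\text{and}\qquad T'\text{ has slopes}\geq-O(1). \end{equation}

\begin{lemma}\label{lem_unstable} Let $V$ be a semistable skew-Hermitian bundle, and let $\ell\subset V_O$ be a line. There is an isotropic subbundle $W\subset V$ of degree 0 with $\ell\subset W_O$. The transform of $V$ along $\ell$ contains $W+\pi^{-1}\ell$ as a subbundle of degree 1, and is therefore unstable.
\end{lemma}
\begin{proof}
Write $V=\Phi(F)$. The form $b$ corresponds to an alternating form on $H^0(F)=V_O$ for which all local functions on $E$ act as self-adjoint operators. If $s$ spans $\ell$ and $u,u'$ are such functions, then $\langle us,u's\rangle=\langle u's,us\rangle=0$. So $s$ generates an isotropic subsheaf of $F$, and we let $W$ be its Fourier--Mukai transform. If $\widetilde s$ is a local section of $W$ lifting $s$, then $\pi^{-1}\widetilde s$ spans the second isotropic line in (II).
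\end{proof}

\begin{definition} A skew-Hermitian bundle of rank $n$ is generic if it has a Lagrangian subbundle which is stable of degree 1. A skew-Hermitian bundle of rank $n$ over $\Q$ is irreducible if it has a Lagrangian subbundle $\Phi(\cO_D)$, where $D\subset E$ is a closed point of degree $m$.
\end{definition}

\begin{lemma}\label{lem_generic}
\begin{enumerate}
\item There are at most four generic bundles with given determinant. Each has the form $V=W\oplus\iota^*W^\vee$. Its automorphism group is $U\rtimes\Gm$, where $U=H^0(W\otimes\iota^*W)$ has dimension $2m$. For each non-zero $\overline s\in W_O^\vee=V_O/W_O$, evaluation at $\overline s$ maps $U$ onto $W_O$.
\item The generic bundles form an open substack of $\cH_n^-$. In each fibre of $\det$, the unstable bundles which are not generic have codimension at least 2.
\item Let $V$ be generic over $\Q$. There is a thin subset of $V_O/W_O$ such that, if the image of $s\in V_O$ lies outside it, then the transform of $V$ along $\Q s$ is irreducible.
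\item Every transform of an irreducible bundle along a rational line is generic.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be unstable, and let $W$ be its largest positive subbundle, of rank $r$ and degree $d$. Then $W$ is isotropic and $V_0=W^\perp/W$ is semistable. Splitting the filtration and orthogonalizing gives an isometry
\begin{equation}\label{eq_split} V\cong (W\oplus\iota^*W^\vee)\perp V_0. \end{equation}
The space $\Hom(\iota^*W^\vee,W)=H^0(W\otimes\iota^*W)$ has dimension $2rd$. It carries an involution, given by $\iota$ followed by exchange of the factors. By the holomorphic Lefschetz formula its trace is $2r$, each of the four fixed points contributing $r/2$. The skew-adjoint maps are the invariant ones, and so have dimension $rd+r$. The self-adjoint maps have dimension $rd-r$.

\begin{enumerate}
\item Here $r=m$ and $d=1$, so every element of $U$ is skew-adjoint. This gives the automorphism group. The bundle $W$ is determined by $\det W$, which is determined by $\det V$ up to 2-torsion. The kernel $W_1$ of $\overline s:W\to\cO_O$ is semistable of degree 0, because $W$ is stable. Hence $H^1(W\otimes\iota^*W_1)=0$, which gives the surjectivity.
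\item The conormal space to the Harder--Narasimhan stratum of $V$ consists of the Higgs fields which map each step of the filtration into the preceding one. Its dimension is at least $r(d-1)+d(n-2r)$, with equality if $W$ is semistable, as it is when $d=1$. This number is 0 if $(r,d)=(m,1)$. Otherwise it is at least 2, because $m\geq2$. The strata are preserved by tensoring with line bundles of degree 0, so they have the same codimension in each fibre of $\det$.
\item If $\overline s\neq0$, then $W_1$ is a Lagrangian subbundle of the transform. Write $W=\Phi(M_1^{-1}[1])$. Then $\Phi$ identifies $W_O^\vee=\Hom(W,\cO_O)$ with $H^0(M_1)$, and $W_1=\Phi(\cO_D)$, where $D$ is the divisor of $\overline s$. As $M_1$ has no base points, the universal divisor is irreducible and generically reduced. So $D$ is a closed point for $\overline s$ outside a thin set.
\item An irreducible bundle is the Fourier--Mukai transform of a sheaf of length $2m$ supported on $D$. Every non-zero isotropic subsheaf defined over $\Q$ is therefore isomorphic to $\cO_D$. By Lemma \ref{lem_unstable}, the transform has a Lagrangian subbundle $W'$ of degree 1 which contains $W_1\cong\Phi(\cO_D)$. A destabilizing subbundle of $W'$ over $\Q$ would meet $W_1$ in a proper non-zero subbundle of degree 0. This is impossible, since $\cO_D$ is simple. So $W'$ is stable.\qedhere
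\end{enumerate}
\end{proof}

\begin{lemma}\label{lem_reach} Let $V\in\cH_n^-(\Qbar)$. Then some sequence of at most $1+\dim\End V$ transforms takes $V$ to a generic bundle.
\end{lemma}
\begin{proof}
Let $p_1,p_2$ be the projections of (II). They are $\PP^{n-1}$-bundles, and are exchanged by an involution. Let $Z_0$ be the closure of the point $V$, and put $Z_{i+1}=p_2(p_1^{-1}Z_i)$. Then $Z_i$ is irreducible, and is the closure of the set of bundles reached in $i$ steps. Its codimension is non-increasing and starts at most at $\dim\End V$. So for some $i\leq\dim\End V$ we have $p_1^{-1}Z_i=p_2^{-1}Z_{i+1}$, and by symmetry $p_1^{-1}Z_{i+1}=p_2^{-1}Z_i$. It follows that a general point of $Z_i$ or $Z_{i+1}$, and its transform along a general line, have the same conormal space. Here we view both spaces inside the endomorphism algebra of the common generic fibre.

These conormal spaces contain the scalars, since the determinant is constant. Suppose that they also contain non-zero Higgs fields of trace 0. Among these, at general points of both $Z_i$ and $Z_{i+1}$, choose $\phi$ with the least order of vanishing $j\geq0$ at $O$. The value of $\pi^{-j}\phi$ at $O$ is non-zero and has trace 0, so it does not preserve a general line $\ell$. Then $\pi^{-j}\phi$ does not preserve the transform along $\ell$, which contradicts the choice of $j$.

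Thus $Z_i$ and $Z_{i+1}$ are components of a fibre of $\det$. By Lemma \ref{lem_unstable}, one of them consists of unstable bundles. By Lemma \ref{lem_generic}(2), its general point is generic.
\end{proof}

\subsection{A bound for all bundles}\label{sec_all}

\begin{proposition}\label{prop_all} In any chart of $\cB_r$ or $\cH_r^-$, the integral of $e^{-\psi}$ over the arithmetic points of size at most $X$ is $O_\epsilon(X^\epsilon)$.
\end{proposition}
\begin{proof}
We argue by induction on $r$, first for $\cB_r$ and then for $\cH_r^-$. Stability always refers to the underlying bundle over $\Q$.

\emph{Step 1: unstable bundles.} We give the argument for $\cH_r^-$. The argument for $\cB_r$ is the same, using the maximal destabilizing subbundle $W$, and diagrams of vector bundles $W\to V\to V_0$ which are generically short exact.

In a given chart, there are finitely many possibilities for the rank $r_1$ and the degree $d$ of the largest positive subbundle. We fix them. Let $\cP$ be the stack of diagrams
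\[ W\to W'\to V,\qquad W'\to V_0, \]
of the following kind. The bundles $W$ and $W'$ have degree $d$ and ranks $r_1$ and $r-r_1$, and the bundles $V$ and $V_0$ are skew-Hermitian. On an open set which is dense in every fibre over the base, the maps identify $W$ with an isotropic subbundle of $V$, $W'$ with $W^\perp$, and $V_0$ isometrically with $W^\perp/W$. Let $\cP^\circ$ be the open substack where these identifications hold everywhere, $W$ is positive, and $V_0$ is semistable. Put $\cM=\cB_{r_1}\times\cH^-_{r-2r_1}$. We need three properties.

(a) \emph{The morphism $\cP\to\cH_r^-$ is proper and representable, and its relative tangent spaces vanish on $\cP^\circ$.} A diagram has no non-trivial automorphisms fixing $V$. The morphism is of finite type, because $W$ and $W'$ are subsheaves of $V$, and $V_0^\vee$ is a subsheaf of $W'^\vee$, all of fixed degree. For the valuative criterion, suppose given $V$ over a discrete valuation ring and a diagram over its fraction field. Saturation extends the diagram uniquely over the generic point of the special fibre. It is now defined outside finitely many closed points of a regular surface, and vector bundles, maps and perfect pairings extend uniquely over these. The last assertion holds because $\Hom(W,V/W)=0$.

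(b) \emph{The morphism $\cP\to\cM$ satisfies the hypothesis of Lemma \ref{lem_psi}(2).} Consider a diagram over an affine base. After shrinking the base, we can find a non-empty $\iota$-stable finite subscheme of $E-E[2]$ along which the identifications hold. Any first order deformation of $(W,V_0)$ is obtained by regluing along the punctured formal neighbourhood of this subscheme, using an endomorphism of $W$ and a skew-adjoint endomorphism of $V_0$. On this neighbourhood $V$ splits as in (\ref{eq_split}), so the pair extends to a skew-adjoint endomorphism of $V$ preserving $W$ and $W'$. Regluing all four bundles lifts the deformation to the diagram. The frames of $V$ and $W'$ extend to the deformation, so we obtain the required vector field.

(c) \emph{The fibres of $\cP^\circ\to\cM$ are classifying stacks of unipotent groups.} Indeed, the splitting (\ref{eq_split}) exists over any affine base, and an automorphism which is trivial on $W$ and $V_0$ is unipotent.

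Present $\cP$ by adding frames of $V$ and $W'$ to a presentation of $\cM$, and let $G_1$ be the group which changes these frames. By (a), each of our unstable arithmetic points $x$ lifts to an arithmetic point $x'$ of $\cP$ whose underlying diagram lies in $\cP^\circ$. By Lemma \ref{lem_psi} and (a)--(c),
\[ \psi(x)\geq\psi(x')-O(1)\geq\psi(W)+\psi(V_0)+\deg(\frg_1y')-O(1). \]
We integrate over the fibres of $\cP\to\cM$ using Lemma \ref{lem_orbit}, and then over $\cM$ using the induction hypothesis. The result is $O(X^\epsilon)$.

\emph{Step 2: stable bundles of degree $d$ prime to $r$.} We apply Lemma \ref{lem_orbit} to the determinant map to $Y=\Pic^d(E)$, with $G$ trivial. We have $\psi\geq\deg(\frg_1y')$ by definition. By the Mordell--Weil theorem, $Y$ has $\ll(\log X)^{O(1)}$ rational points of height $X^{O(1)}$. So these bundles also contribute $O(X^\epsilon)$. This includes the case of $\cB_1$.

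\emph{Step 3: the remaining bundles.} Let $x'$ be obtained from $x$ by (I) or (II), using a shortest line $\ell$. By Lemma \ref{lem_psi} and (\ref{eq_short}),
\[ \psi(x)\geq\psi(x,\ell)-O(1)\geq\psi(x')+\deg T'-O(1). \]
For fixed $x'$, Lemma \ref{lem_lattices}(1) and (\ref{eq_short}) show that the sum of $e^{-\deg T'}$ over the possible lines $\ell'$ is $O(\log X)$. The integral of $e^{-\psi}$ over a set of points $x$ is therefore at most $O(\log X)$ times its integral over the corresponding set of points $x'$.

In $\cH_r^-$, one such step takes a semistable bundle to an unstable one, by Lemma \ref{lem_unstable}. In $\cB_r$, fewer than $r$ steps make the degree congruent to 1 modulo $r$, and the bundle is then either stable or unstable. So Steps 1 and 2 complete the proof.
\end{proof}

\subsection{A sharp bound}\label{sec_sharp}

In this subsection we fix a chart of $\cH_n^-$, and consider only bundles with a fixed determinant. We write $c^+=\max(c,0)$.

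\begin{lemma}\label{lem_mass} There are constants $C,\eta>0$ such that the following hold for all $c\in\R$ and $t\geq1$.
\begin{enumerate}
\item The generic arithmetic points with $\chi\leq c$ have mass $O(e^c)$.
\item Among them, consider those for which $V_O$ contains a line of degree at least $-t$ along which the transform is not irreducible. These have mass $O(e^{c+Ct-\eta c^+})$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem_generic}(1), we can fix $V=W\oplus\iota^*W^\vee$ and a point $y\in Y(\Q)$ representing it. Its stabilizer is $A=U\rtimes\Gm$. By Lemma \ref{lem_generic}(2), its orbit $Z$ is open in a fibre of the smooth map $\det$. The closure of $Z$ in $Y$ is smooth and consists of unstable bundles, so the complement of $Z$ in it has codimension at least 2. Since $\Pic^0(E)$ has trivial tangent bundle, we have $\chi=\deg(\frg y)+O(1)$.

Choose equations for the boundary of $Z$ in $\PP^N$. For a point of $Z(\Q_v)$, let $q_v^{-1}$ be the largest of their normalized absolute values, and put $q=\prod_vq_v$. We claim that for some $\kappa>0$,
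\begin{equation}\label{eq_moment} \int_{Z(\A)\cap\Omega}q^\kappa\,d\nu<\infty. \end{equation}
Each local factor is finite for small $\kappa$. For almost all $p$, the set where $q_p=1$ has measure 1. For $j\geq1$, the part of $\Omega_p$ where $q_p\geq p^j$ has measure $O(p^{-2})$, by the codimension bound. It also has measure $O(p^{-j/D})$ for a constant $D$, as one sees from a resolution of the boundary with good reduction at $p$. So the local factor is $1+O(p^{-3/2})$ for small $\kappa$, which proves the claim.

Write $a\in A(\A)$ as $a=ua_0$, where $u\in U(\A)$ and $a_0$ is an idele acting on $W$ by scalars, and put $\rho=|a_0|^{-1}$. The right-invariant measure is $du\,d^\times a_0$. As $\Gm$ acts on $U$ with weight 2, replacing $g$ by $ag$ adds $4m\log\rho$ to $\deg(\frg y)$. We apply (\ref{eq_orbit}), taking $F$ to be $e^{\deg(\frg y)}$ times the indicator function of the set whose mass we want. In the first part, the inner integral is $O(e^c)$ and the outer measure is finite. This proves the first part, and also the second when $c\leq0$.

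Now let $c>0$ and $Q\geq2$. By (\ref{eq_moment}), the points with $q>Q$ contribute $O(e^cQ^{-\kappa})$. Those with $\chi\leq c/2$ contribute $O(e^{c/2})$. Consider the remaining points. The map $G\to Z$ has sections over the members of a finite open cover. By the Nullstellensatz, we can therefore write $g=ag'$, where $g'$ has size $Q^{O(1)}$ and depends only on the point of $Z(\A)$. The lattices at $(y,g)$ and at $(y,a)$ then differ by norms and denominators $Q^{O(1)}$. In particular, $\rho\geq e^{c/8m}Q^{-O(1)}$.

Choose coordinates $V_O=W_O\oplus W_O^\vee=\Q^m\oplus\Q^m$, and take $a_0\in\R_{>0}\times\widehat\Z^\times$. A line as in the second part contains a non-zero rational vector $(w,\overline s)$ such that
\[ \overline s\in\Z^m,\quad \|\overline s\|\leq R\rho,\qquad w-u\overline s\in\{\xi\in\R^m:\|\xi\|\leq R/\rho\}\times\widehat\Z^m, \]
where $R=e^tQ^{O(1)}$. If $\overline s=0$, then $\rho\leq R$. Otherwise $\overline s$ lies in the thin set of Lemma \ref{lem_generic}(3), which leaves $O((R\rho)^{m-1/3})$ possibilities. For each of them, the homomorphism
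\[ U(\Q)\backslash U(\A)\to\Q^m\backslash\A^m,\qquad u\mapsto u\overline s, \]
is surjective, by Lemma \ref{lem_generic}(1), and so preserves Haar measure. A suitable $w$ therefore exists only for a proportion $O((R/\rho)^m)$ of the elements $u$. In all cases, the proportion of $u$ which contribute is $O(R^{2m}\rho^{-1/3})$. The total mass is thus
\[ \ll e^{c/2}+e^cQ^{-\kappa}+e^{c+2mt-c/24m}Q^{O(1)}. \]
We conclude by taking $Q=2e^{\eta_1c}$, with $\eta_1>0$ small.
\end{proof}

\begin{proposition}\label{prop_sharp} There are constants $C,\eta>0$ with the following property. For all $c\in\R$ and $t\geq1$, the arithmetic points with $\chi\leq c$ for which $V_O$ has slopes in $[-t,t]$ have mass
\[ \ll e^c\big(1+e^{Ct-\eta c^+}\big). \]
\end{proposition}
\begin{proof}
Let $x_0$ be such a point, and let $x_1$ be its transform along a shortest line. The points $x_0$ which are generic have mass $O(e^c)$, by Lemma \ref{lem_mass}.

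Suppose next that $x_1$ is generic. The shortest line has degree $d+O(1)$ for an integer $d\geq0$. Then $\deg T'$ and $-\deg T$ are both $nd+O(1)$, so $\chi(x_1)\leq c-2nd+O(1)$. By Lemma \ref{lem_lattices}(1), there are $O(e^{nd})$ choices of $\ell'$ for each $x_1$. These points $x_0$ therefore have mass $\ll\sum_{d\geq0}e^{nd}e^{c-2nd}\ll e^c$.

Suppose finally that neither $x_0$ nor $x_1$ is generic. By Lemma \ref{lem_reach}, a bounded number of further transforms over $\Qbar$ leads to a generic bundle. At each stage, the lines after which this remains possible in the remaining number of steps form a non-empty open subset of $\PP(V_O)$. Its complement lies in a hypersurface of bounded degree, as we are working in a family of finite type. If $V_O$ has slopes $O(t)$, then a combination of reduced basis vectors with bounded coefficients spans such a line, of degree $O(t)$. The fibre at $O$ of the transform again has slopes $O(t)$.

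We thus obtain arithmetic points $x_0,x_1,\dots,x_j$, with $2\leq j\ll 1$, of which only the last is generic. Each step changes $\chi$ by $O(t)$, and can be reversed in $e^{O(t)}$ ways, by (\ref{eq_lines}). The point $x_{j-2}$ is a transform of $x_{j-1}$ and is not generic. So $x_{j-1}$ is not irreducible, by Lemma \ref{lem_generic}(4). Hence $x_j$ is counted by Lemma \ref{lem_mass}(2), with $c+O(t)$ and $O(t)$ in place of $c$ and $t$. This gives the second term in the bound.
\end{proof}

\section{Bielliptic curves}\label{sec_curves}

We now prove the estimate from which the theorems of the introduction follow.

\begin{theorem}\label{thm_count} We have $\sum_{f\in\cF^\circ(X)}\#\Gbar_f\ll X^n$.
\end{theorem}

If $f$ is an integer multiple of $f_0$, then $\Gbar_f\subset\Gbar_{f_0}$. Since $\sum_{j\geq 1}j^{-n}$ converges, it is enough to treat primitive $f$.

\subsection{Construction of bundles}\label{sec_construction}

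Let $\cT$ be the stack of triples $(D,I,\beta)$, where $D\subset E$ is an effective divisor of degree $n$, $I$ is a line bundle on $D$, and $\beta:I^2\to\omega_D$ is an isomorphism. The pairs $(D,I)$ form an open substack of the stack of sheaves of length $n$, and $\beta$ is the same thing as an isomorphism $I\cong\mathcal{E}xt^1(I,\omega_E)$. So $\Phi(I)$ carries a perfect pairing, which is Hermitian since it is symmetric on $H^0(I)$. By \S\ref{sec_bundles}, this identifies $\cT$ with an open substack of $\cH_n^+$. The map $\cT\to\Sym^nE$ is \'etale, because square roots of line bundles lift uniquely through nilpotent thickenings. We fix a presentation $\cT=[Y/G]$, and enlarge $S$ so that all of this extends over $\Z[1/S]$.

Fix an invariant differential $\omega$. Taking polar parts of multiples of $\omega/f$ gives an isomorphism $\beta_f:M^2|_{D_f}\to\omega_{D_f}$, for any non-zero section $f$. For $\delta\in K_f^\times$, let $V_{f,\delta}$ be the Hermitian bundle attached to $(D_f,M|_{D_f},\delta\beta_f)$. Its isomorphism class determines $D_f$, and for given $f$ it is equivalent to the class of $\delta$ modulo squares. Its determinant depends only on $M$. Its endomorphism algebra is $K_f$, and its fibre at $O$ is free of rank 1 over $K_f$.

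\begin{proposition}\label{prop_points} There is a chart of $\cH_n^+$ with the following property. Let $f\in\cF(X)$ be primitive, let $\delta\in\Gamma_f$, and put $V=V_{f,\delta}$. Then $V$ underlies a set of arithmetic points of mass $\gg1$, all of which have size $X^{O(1)}$ and satisfy $\chi\leq n\log X+O(1)$. Moreover, the quadratic space $V_P$ is split for every closed point $P$ of $E[2]$.
\end{proposition}
\begin{proof}
Let $p\notin S$. Up to a square, $\delta$ is a unit of $R_f\otimes\Z_p$: either this order is maximal, or $p\in S_f$ and $\delta$ is itself a square. So $V$ extends to a point of $\cT(\Z_p)$.

Let $v\in S\cup\{\infty\}$. Then $V\cong V_{f,1}$ over $\Q_v$. Multiplying $f$ by a square in $\Q_v^\times$ does not change this bundle, and moves $f$ into a fixed compact subset of $\Q_v^n-\{0\}$. Since $f\mapsto V_{f,1}$ is a morphism from the variety of non-zero sections to $\cT$, the bundle $V$ is represented in a fixed compact subset of $Y(\Q_v)$.

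These local representatives define an arithmetic point $(y,g)$ in a fixed chart of $\cT$. By Minkowski's theorem, we can take $\delta$ to be an algebraic integer whose conjugates are $X^{O(1)}$. Then $y$ can be chosen of height $X^{O(1)}$. The local isomorphisms just used are given by square roots of $\delta$, up to units and, at the places in $S\cup\{\infty\}$, scalars of size $X^{O(1)}$. So $g$ also has size $X^{O(1)}$. After enlarging $\Omega$, we can multiply $g$ on the right by a fixed compact neighbourhood of the identity. As the stabilizer of $y$ has order at most $2^n$, the resulting set has mass $\gg1$.

The variety $\Sym^nE$ is a $\PP^{n-1}$-bundle over $E$, and $\cT$ is \'etale over it. Hence $\chi=n\log\|f\|+O(1)$.

Finally, let $M_P$ be the twist of $M$ by the 2-torsion line bundle corresponding to $P$, so that $V_P=H^0(D_f,M_P)$. If $\delta=1$, then $H^0(E,M_P)$ is a Lagrangian, by the residue theorem. In general, the discriminant of $V_P$ is multiplied by $N_{K_f/\Q}(\delta)$. This norm is positive and has even valuations, so it is a square. At the places above $S\cup\{\infty\}$, the form is isomorphic to the one with $\delta=1$. At the other places it is unimodular with split discriminant, and hence split. The Hasse--Minkowski theorem completes the proof.
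\end{proof}

\subsection{Special subspaces}

Let $V$ be Hermitian. We identify $\wedge^2V_O$ with the space of skew-adjoint endomorphisms of $V_O$. The residue at $O$ of a self-adjoint section of $(\End V)(O)$ lies in this space.

\begin{definition} A non-zero isotropic subspace $\Lambda_0\subset V_O$ is special if there is a space of self-adjoint sections of $(\End V)(O)$ which generates a nilpotent algebra, and whose residues include every element of $\Lambda_0\wedge\Lambda_0^\perp$.
\end{definition}

\begin{lemma}\label{lem_special} Over $\Qbar$, the number of special subspaces of $V_{f,1}$ is bounded independently of $f$.
\end{lemma}
\begin{proof}
The condition is constructible in $(f,\Lambda_0)$, so it is enough to prove finiteness for each bundle $V=V_{f,1}$. If this fails, then there is a special subspace $\Lambda_0$ over the algebraic closure $k$ of $\Qbar(t)$ which is not defined over $\Qbar$. Let $\partial=d/dt$, acting on $k$ and on $V_k$. The nilpotent algebra strictly lowers a flag of subbundles of $V_k$.

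Choose a local basis of $V_k$ adapted to this flag, and let $\xi$ be the endomorphism which sends each basis vector to its derivative. A different adapted basis changes $\xi$ by an endomorphism preserving the flag. So for each of our sections $\phi$, the function $\tr(\xi\phi)$ is globally defined on $E_k$. It has at most a simple pole at $O$ and no other pole, and hence $\tr(\xi(O)\res\phi)=0$.

Any two flags in a vector space have a common adapted basis. We can thus assume that our basis at $O$ is also adapted to $\Lambda_0\subset\Lambda_0^\perp$. Let $s\in\Lambda_0$ and $s'\in\Lambda_0^\perp$. Then $\xi s\equiv\partial s$ modulo $\Lambda_0$, and $\xi s'\equiv\partial s'$ modulo $\Lambda_0^\perp$. Taking $\res\phi=s\wedge s'$ and differentiating $\langle s,s'\rangle=0$, we find
\[ 0=\langle\xi s,s'\rangle-\langle\xi s',s\rangle=\langle\partial s,s'\rangle-\langle\partial s',s\rangle=2\langle\partial s,s'\rangle. \]
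Thus $\partial\Lambda_0\subset\Lambda_0$, and $\Lambda_0$ is defined over $\Qbar$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem_few} Let $f\in\cF^\circ(X)$. The elements $\delta$ for which $V_{f,\delta}$ has a special subspace over $\Q$ lie in $O(1)$ classes of $K_f^\times/\Q^\times K_f^{\times2}$.
\end{lemma}
\begin{proof}
Multiplication by a square root of $\delta$ in $K_f\otimes\Qbar$ identifies $V_{f,\delta}$ with $V_{f,1}$ over $\Qbar$. Suppose that rational special subspaces $\Lambda_0$ and $\Lambda_0'$, for $\delta$ and $\delta'$, become equal in this way. Put $r=\sqrt{\delta}/\sqrt{\delta'}$. For each Galois automorphism $\sigma$, the element $\sigma(r)/r\in\{\pm1\}^n$ then preserves $\Lambda_0\otimes\Qbar$. The subalgebra of $K_f$ preserving $\Lambda_0$ is a proper subfield, hence is $\Q$. So $\sigma(r)/r=\pm1$ for all $\sigma$, which means that $\delta/\delta'\in\Q^\times K_f^{\times2}$. Now apply Lemma \ref{lem_special}.
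\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm_count}]
By Lemma \ref{lem_few}, it is enough to show that the arithmetic points $x$ of Proposition \ref{prop_points} with no rational special subspace have mass $O(X^n)$. Put $L=\log X$.

We apply Lemma \ref{lem_lattices}(3) to each fibre $V_P$, $P\in E[2]$, over the residue field of $P$. Unless stated otherwise, we take $\Lambda_P$ to be the span of $v_1,\dots,v_m$, so that its slopes are $\geq-O(1)$. The numbers $d_i$ and the vectors $v_i,v_i^*$ will refer to $P=O$. Let $x'$ be the point $x$ together with its Lagrangians, and let $z$ be the arithmetic point of $\cH_n^-$ given by (III). Put $\lambda=\sum_P\deg\Lambda_P$. For any choice of Lagrangians, Lemma \ref{lem_psi} gives
\begin{equation}\label{eq_transfer} \chi(z)=\chi(x)-2m\lambda+O(1),\qquad \psi(x')\geq\psi(z)+(m+1)\lambda-O(1). \end{equation}
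We call the collection of slopes of the $\Lambda_P$, rounded to integers, the \emph{shape} of $x'$. Let $\alpha>0$ be a small constant, to be fixed in the first of the following two cases.

\emph{Case 1: $d_1<\alpha L$.} The fibre of $z$ at $O$ has slopes of absolute value at most $\alpha L+O(1)$. For each integer $j\geq0$, there are $O((1+j)^{4m})$ shapes with $\lambda=j+O(1)$. Given $z$ and such a shape, there are $O(e^{(m+1)j})$ choices of $x'$, by Lemma \ref{lem_lattices}(2). By (\ref{eq_transfer}) and Proposition \ref{prop_sharp}, the mass in this case is
\[ \ll X^n\sum_{j\geq0}(1+j)^{4m}e^{-(m-1)j}\Big(1+X^{C\alpha}e^{-\eta(nL-2mj)^+}\Big). \]
For $j\leq L/2$, the second term in the bracket is at most $X^{C\alpha-\eta m}$. The terms with $j>L/2$ add up to $O(X^{C\alpha-1/3})$, because $m\geq2$. We fix $\alpha$ with $C\alpha<\min(\eta m,1/3)$. The mass is then $O(X^n)$.

\emph{Case 2: $d_1\geq\alpha L$.} Let $R$ be a large constant. Among the numbers $\gamma=\alpha R^{-j}$ with $0\leq j<m$, there is one for which no $d_i$ lies in $[\tau L,\gamma L)$, where $\tau=\gamma/R$. We treat each $\gamma$ separately. The constants in the terms $O(\tau)$ and $O(\tau L)$ below are independent of $R$.

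Let $\Lambda_0\neq0$ be spanned by the $v_i$ with $d_i\geq\gamma L$. Let $\Lambda^1$ be spanned by $\Lambda_0$ and the remaining $v_i$, and let $\Lambda^2$ be spanned by $\Lambda_0$ and the $v_i^*$ dual to these remaining vectors. These two Lagrangians span $\Lambda_0^\perp$. For $\Lambda=\Lambda^1$ or $\Lambda^2$, the slopes of $\Lambda_0\wedge\Lambda$ are at least $(\gamma-\tau)L-O(1)$, and those of $\wedge^2(\Lambda/\Lambda_0)$ are $O(1+\tau L)$.

Consider the arithmetic point $(x,\Lambda)$ of the stack of Hermitian bundles with a Lagrangian at $O$ alone. By Serre duality, its cotangent space $H(x,\Lambda)$ consists of the self-adjoint sections of $(\End V)(O)$ with residue in $\wedge^2\Lambda$. Let $N_\Lambda$ be the span of the lattice vectors in $H(x,\Lambda)$ of norm at most $\epsilon_0$, a small constant. Then $h(H(x,\Lambda))=\deg N_\Lambda+O(1)$, so (\ref{eq_psi}) gives
\begin{equation}\label{eq_higgs} \psi(x,\Lambda)\leq nL-\deg\wedge^2\Lambda+\deg N_\Lambda+O(1). \end{equation}

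The space $N_{\Lambda^1}+N_{\Lambda^2}$ generates a nilpotent algebra. Indeed, the trace of a product of $j$ of the small vectors is an element of $H^0(E,\cO(jO))$, with bounded denominator and with norm $O(\epsilon_0^j)$. For $j$ below any given bound, it therefore vanishes if $\epsilon_0$ is small. The vanishing of these traces for all $j$ up to a bound depending on $n$ implies nilpotence \cite{Pro}. As $\End V=K_f$ has no non-zero nilpotent elements, the bounded map $\res:N_\Lambda\to\wedge^2\Lambda$ is injective.

Since $\Lambda_0$ is not special, we can choose $\Lambda\in\{\Lambda^1,\Lambda^2\}$ such that $\res N_\Lambda$ does not contain $\Lambda_0\wedge\Lambda$. The intersection of these two spaces then has degree at most $\deg(\Lambda_0\wedge\Lambda)-(\gamma-\tau)L+O(1)$. It follows that
\[ \deg N_\Lambda\leq\deg\wedge^2\Lambda-\gamma L+O(1+\tau L). \]
We now take $\Lambda_O=\Lambda$, keeping the other $\Lambda_P$ as before. For $P\neq O$ we have $h(\wedge^2\Lambda_P^\vee)=O(1)$. So (\ref{eq_transfer}), Lemma \ref{lem_psi}(1) and (\ref{eq_higgs}) give
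\[ \psi(z)+(m+1)\lambda\leq\psi(x,\Lambda)+O(1)\leq(n-\gamma+O(\tau))L+O(1). \]

There are $\ll L^{4m}$ shapes. By Lemma \ref{lem_lattices}(2), the number of points $x'$ above $z$ with a given shape is
\[ \ll e^{(m+1)\lambda+O(\tau L)}\ll X^{n-\gamma+O(\tau)}e^{-\psi(z)}. \]
By Proposition \ref{prop_all}, the mass in this case is $O(X^{n-\gamma+O(\tau)+\epsilon})$. This is $O(X^n)$ once $R$ is large and $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_rank} and \ref{thm_moments}]
Let $0<\sigma<1$. By Lemma \ref{lem_descent} and H\"older's inequality, there is a constant $C_\sigma$ such that
\[ \sum_{f\in\cF^\circ(X)}s(f)^\sigma\leq\Big(\sum_{f\in\cF^\circ(X)}\#\Gbar_f\Big)^\sigma\Big(\sum_{f\in\cF(X)}C_\sigma^{\#S_f}\Big)^{1-\sigma}. \]
This is $O_\sigma(X^n)$, by Theorem \ref{thm_count} and Lemma \ref{lem_sieve}. By Lemmas \ref{lem_descent} and \ref{lem_sieve}, the remaining $f\in\cF(X)$ contribute $O(X^{n-1/3+O(\sigma)})$, which is $O(X^n)$ for small $\sigma$. This proves Theorem \ref{thm_moments}. Theorem \ref{thm_rank} follows, since $\rank J_f(\Q)\leq\log_2\#\Sel_2J_f\ll_\sigma(\#\Sel_2J_f)^\sigma$.
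\end{proof}

\subsection{An example}

Special subspaces do occur, and the trivial class provides one. Take $m\geq3$ and $V=V_{f,1}$. The restriction map $M\to M|_{D_f}$ gives a Lagrangian subbundle $W=\Phi(M)\subset V$, which is stable of degree $-1$. Sections of $(W\otimes\iota^*W)(O)$ define maps $V\to V/W\to W(O)$, and the product of any two of these is zero.

This space of sections has dimension $m^2-2m$. The adjoint involution has trace $m$ on it, since $O$ contributes $-m/2$ to the Lefschetz formula and each of the other three fixed points contributes $m/2$. The self-adjoint part thus has dimension $m(m-1)/2$. The residue map is injective on it, because $K_f$ is reduced, and so its image is all of $\wedge^2W_O$. Hence $W_O=H^0(E,M)$ is special.

\end{document}
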